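# Spatial growth-fragmentations and the Markovian pleated plane

Claude

*Autonomous unpublished manuscript*

**Summary.** We classify the random pleated planes in hyperbolic space $\mathbb H^d$, $d\ge3$, that are Möbius invariant and have the spatial Markov property of Curien and Werner. There is exactly one in each dimension. It is described by a spatial growth-fragmentation in $\mathbb R^{d-1}$, which for $d=3$ is Mueller's dipole cascade. The surface is dense in $\mathbb H^d$ when $d\le 8$. When $d\ge9$ it is a properly embedded disc bounded by a Jordan curve, whose Hausdorff dimension is the smaller root of an explicit cumulant function. This yields conformally invariant laws on simple curves in $\mathbb R^n$, $n\ge8$, of dimension strictly between $2$ and $n/2$.

## 1. Introduction and main results

Let us fix $d\ge3$, write $n=d-1$, and regard the half-space $\mathbb R^n\times(0,\infty)$ as the hyperbolic space $\mathbb H^d$. Its isometry group $G$ acts on $\widehat{\mathbb R}^n=\mathbb R^n\cup\{\infty\}$ by Möbius transformations. We identify $\mathbb H^2$ with the vertical half-plane above $\mathbb Re_1$, so that $\mathrm{PSL}_2(\mathbb R)\subset G$.

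Da Silva and Pardo [DP] introduced *spatial growth-fragmentations*, which are branching systems whose cells have sizes in $\mathbb R^n$. They found one by slicing a Brownian excursion in this half-space with horizontal hyperplanes, a procedure that singles out the point $\infty$. Much of the interest in real-valued growth-fragmentations comes from their role in two-dimensional random geometry [BBCK, MSW]. It is natural to ask whether spatial ones describe a conformally invariant geometry in higher dimensions. We show that one of them does, that it is forced by symmetry and a Markov property, and that its geometry changes at a critical dimension.

A *triangulation* $\mathbf T$ is a collection of disjoint open ideal triangles that covers almost all of $\mathbb H^2$. A *pleated map* on $\mathbf T$ is a $1$-Lipschitz map $f:\mathbb H^2\to\mathbb H^d$ that preserves distances on each triangle. A *pleated plane* is a pair $(\mathbf T,[f])$, where $[f]$ is the class of $f$ modulo left composition by $G$. A *rotation* about a geodesic of $\mathbb H^d$ is an isometry fixing it pointwise. These rotations form a copy of $O(n)$.

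Fix $o\in\mathbb H^2$ and write $T(p)$ for the triangle containing $p$. We call a random pleated plane *invariant* and *Markovian* if it satisfies, respectively:

**(I)** For every $\varphi\in\mathrm{PSL}_2(\mathbb R)$, the pair $(\varphi\mathbf T,[f\circ\varphi^{-1}])$ has the law of $(\mathbf T,[f])$.

**(M)** Let $e$ be a uniformly chosen side of $T(o)$. Choose the representative $f$ uniformly among those that fix $e$ pointwise. Given $e$, the restrictions of $(\mathbf T,f)$ to the two sides of $e$ are independent.

These are the axioms of Curien and Werner [CW], with the surface now free to bend.

A *dipole* is an ordered pair $(x,y)$ of distinct points of $\mathbb R^n$, and its *size* is the vector $y-x$. In the *dipole cascade*, each dipole $(x,y)$ independently splits into $(x,v)$ and $(v,y)$ at rate

$$K_{x,y}(\mathrm dv)=\frac1{|\mathbb S^{n-1}|}\left(\frac{|x-y|}{|x-v|\,|v-y|}\right)^{n}\mathrm dv ,$$

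and thereby creates the ideal triangle with vertices $x,v,y$. The total rate is infinite, and we refer to Section 3 for the construction.

**Theorem 1.1.** *For every $d\ge3$ there is exactly one law of an invariant Markovian pleated plane in $\mathbb H^d$. With $f$ normalised as in* (M), *and given the endpoints $x,y$ of $e$, the images of the triangles beyond $e$ are distributed as the triangles of the dipole cascade started from $(x,y)$. The sizes in this cascade form an isotropic spatial growth-fragmentation of index $0$, with cumulant function*

$$\kappa(q)=\psi(1)+\psi\Big(\frac n2\Big)-\psi\Big(\frac q2\Big)-\psi\Big(\frac{n-q}2\Big),\qquad 0<q<n,\tag{1.1}$$

*where $\psi=\Gamma'/\Gamma$.*

We call this object the *Markovian pleated plane*. Our main result describes its shape.

**Theorem 1.2.** *The following hold almost surely for the Markovian pleated plane.*

1. *If $3\le d\le8$, the image under $f$ of every half-plane of $\mathbb H^2$ is dense in $\mathbb H^d$.*
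2. *If $d\ge9$, then $f$ extends to a topological embedding of the closed disc $\mathbb H^2\cup\partial\mathbb H^2$ into $\mathbb H^d\cup\widehat{\mathbb R}^n$. The image of $\partial\mathbb H^2$ is a Jordan curve in $\widehat{\mathbb R}^n$. Each of its non-trivial arcs has Hausdorff dimension $\delta_n$, the unique root of $\kappa$ in $(2,n/2)$.*

For instance $\delta_8\approx2.76$, and $\delta_n\to2$ as $n\to\infty$. For $n\ge8$, the arc beyond $e$ defines laws $P_{x,y}$ on simple curves from $x$ to $y$. By Lemma 3.1(ii) below, they satisfy $\phi_*P_{x,y}=P_{\phi(x),\phi(y)}$ for every Möbius map $\phi$. These conformally invariant curves are not Brownian, since their dimension exceeds $2$.

**Related works.** The closest result is that of Curien and Werner, which we use in the uniqueness proof.

> **Theorem** [CW]. There is exactly one law of a $\mathrm{PSL}_2(\mathbb R)$-invariant random triangulation such that, given a uniformly chosen side $e$ of $T(o)$, the parts of the triangulation on the two sides of $e$ are independent.

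Their construction rests on a Poisson point process and its reversibility, and Section 4.2 follows that idea. Approximating a pleated surface by bending along finitely many leaves is classical, see Bonahon [Bo].

Cell systems go back to Bertoin [Be], and the vector-valued framework is that of [DP], which builds on [AD]. Changing the cell that one follows is Shi's bifurcator idea [Sh]. The link between a positive cumulant and explosion is due to Bertoin and Stephenson [BS]. Our dimension computation is in the spirit of [MW], but without a separation condition. The bound $\delta_n<n/2$ parallels the results of [LS, SWX] on branching processes in hyperbolic spaces and groups.

For $n=2$, the kernel $K$ is that of Mueller's model of high-energy scattering [Mu], and (1.1) is the BFKL characteristic function [BL]. Its conformal symmetry is well known, and other transverse dimensions have been considered in physics, see [BC]. We claim no novelty for the kernel or its eigenvalues. To our knowledge, the classification, the critical dimension and the curves are new.

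Section 2 shows that every triangulation has a canonical random bending. Section 3 constructs the cascade and computes its cumulant. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5.

## 2. Haar bending of a triangulation

Fix a triangulation $\mathbf T$. By the Arzelà–Ascoli theorem, the set $\mathcal P(\mathbf T)$ of classes of pleated maps is compact for locally uniform convergence.

To *bend* $f$ along a side $e$ of a triangle is to compose it, on one side of $e$, with a rotation about $f(e)$. The result is again a pleated map. A Haar-distributed rotation defines a Feller kernel $B_e$ on $\mathcal P(\mathbf T)$, which does not depend on the side that is moved. These kernels are idempotent. They also commute, because for two distinct sides one may move two disjoint half-planes.

**Proposition 2.1.** *Exactly one probability measure on $\mathcal P(\mathbf T)$ is invariant under all the $B_e$. For any triangle $T_0$, it is also the only one invariant under $B_{e_T}$ for all $T\ne T_0$, where $e_T$ is the side of $T$ facing $T_0$.*

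We call it the *Haar bending* of $\mathbf T$.

**Proof.** For existence, apply the first $k$ kernels to the inclusion $\mathbb H^2\subset\mathbb H^d$ and take a subsequential limit.

Now let $f,f'$ be random pleated maps whose laws are invariant under the $B_{e_T}$. Normalise both to be the identity on $T_0$, and fix $p_0\in T_0$. By Fubini's theorem in polar coordinates, almost every $p$ lies in a triangle and is such that the triangles cover almost all of the segment $[p_0,p]$. Take such points $p_1,\dots,p_m$ within distance $R$ of $p_0$, and take $\eta\in(0,1)$.

Choose a finite set $S$ of triangles meeting these segments, which contains every $T(p_i)$, $0\le i\le m$, and covers each segment up to length $\eta$. Each $T\in S\setminus\{T_0\}$ has a parent $\widehat T$, the element of $S$ preceding it on any of the segments that meets $T$. Let $\eta_T$ be the smallest gap between $\widehat T$ and $T$ along these segments.

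We bend both maps along the sides $e_T$, $T\in S\setminus\{T_0\}$, from $T_0$ outwards. We couple the rotations so that the current maps $F,F'$ satisfy $F'=A_TF$ on each treated triangle $T$, for some $A_T\in G$. Start with $A_{T_0}=\mathrm{id}$.

Suppose that $\widehat T$ has been treated. Then $F'$ and $A_{\widehat T}F$ agree on the side $\hat e$ of $\widehat T$ facing $T$. The geodesics $\hat e$ and $e_T$ do not cross, and they contain points at distance $\eta_T$. Unit segments around these points therefore stay within $C\eta_T$ of each other. Both maps are $1$-Lipschitz and isometric on $e_T$. Hence there is $a\in G$ with

$$F'=aA_{\widehat T}F\ \text{ on }e_T,\qquad \operatorname{dist}(a,\mathrm{id})\le C_R\,\eta_T,$$

where $\operatorname{dist}$ is a right-invariant Riemannian distance on $G$.

Put $A_T=aA_{\widehat T}$. On $T$ we have $F'=U_0A_TF$ for some rotation $U_0$ about $F'(e_T)$. Bend $F$ beyond $e_T$ by a Haar rotation $U$. Bend $F'$ by $A_TUA_T^{-1}U_0^{-1}$, which is also Haar distributed given the past. Afterwards $F'=A_TF$ on $T$, and later bendings do not move $T$.

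At the end, $\operatorname{dist}(A_{T(p_i)},\mathrm{id})\le C_R\eta$, so $F(p_i)$ and $F'(p_i)$ are within $C_R'\eta$ of each other. The classes $[F]$ and $[F']$ have the laws of $[f]$ and $[f']$. Letting $\eta\to0$ shows that the mutual distances of the $f(p_i)$ have the same joint law as those of the $f'(p_i)$. These distributions determine the law of the class. ∎

## 3. The dipole growth-fragmentation

### 3.1 Construction of the cell system

Let $\iota(v)=v/|v|^2$ and $a_\lambda(v)=\lambda v$. For $z\in\mathbb R^n\setminus\{0\}$, set

$$R_z(v)=v+z,\qquad L_z=\iota\,R_{\iota(z)}\,\iota .$$

Then $L_z$ sends $(0,\infty)$ to $(0,z)$, and $R_z$ sends it to $(z,\infty)$. Conjugation by $a_\lambda U$, with $U\in O(n)$, turns $L_z,R_z$ into $L_{\lambda Uz},R_{\lambda Uz}$. For $r>0$ we write $L_r,R_r\in\mathrm{PSL}_2(\mathbb R)$ for the maps with $z=re_1$.

A *state* is a pair $c=(\sigma,g)\in\mathrm{PSL}_2(\mathbb R)\times G$. It has a *side* $\sigma(0,\infty)$, a *half-plane* $O_c=\sigma(\{\operatorname{Re}>0\})$ and a dipole $(x,y)=(g(0),g(\infty))$, whose endpoints may now lie in $\widehat{\mathbb R}^n$.

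A *mark* $z=r\theta$, with $r>0$ and $|\theta|=1$, splits $c$ into a left child $(\sigma L_r,gL_z)$ and a right child $(\sigma R_r,gR_z)$. It creates the triangle with vertices $\sigma(0),\sigma(r),\sigma(\infty)$, on which we set

$$f\big(\sigma(s+ih)\big)=g(s\theta,h).\tag{3.1}$$

Thus $O_c$ is divided into this triangle and the half-planes of the two children. The triangle is mapped isometrically onto the one with vertices $x,g(z),y$.

Let $\mu(\mathrm dz)=r^{-1}\mathrm dr\,\mathrm d\theta$, where $\mathrm d\theta$ is the uniform probability on the sphere. The Eve cell starts from $c$ and receives marks according to a Poisson point process of intensity $\mathrm dt\,\mu(\mathrm dz)$. At each mark it moves to the right child if $|z|\le1$, and to the left child otherwise. In a matrix realisation of $G$, these steps differ from the identity by $O(\min(r,1/r))$, which is $\mu$-integrable. Their ordered product is therefore a pure-jump path of locally finite variation.

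The child left aside starts a new, independent cell, and so on. We call the resulting system the *cascade* from $c$. A *lineage* is a path in its genealogy that starts from Eve and passes to the newborn cell at finitely many marks in each bounded time interval.

### 3.2 Changing the cell that is followed

We consider three *rules* $\rho$:

- **(a)** $\rho\equiv\lambda$, a positive constant;
- **(b)** $\rho=|\sigma^{-1}(\infty)|$, when the initial half-plane is bounded in the Euclidean sense;
- **(c)** $\rho=|g^{-1}(\infty)|$, when the initial dipole has finite endpoints.

**Lemma 3.1.**

*(i) For each rule, there is almost surely an infinite lineage that takes the right child exactly when $|z|\le\rho(c_{t-})$. Its marks form a Poisson point process of intensity $\mathrm dt\,\mu(\mathrm dz)$. Given these marks, the children it leaves aside start independent cascades. Iterating this decomposition reaches every triangle in finitely many generations.*

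*(ii) The triangles, with their times and the maps (3.1), have the same law from $(\sigma,g)$ as from $(\sigma a_\lambda,ga_\lambda U)$, for $\lambda>0$ and $U\in O(n)$. In particular, the law of the image triangles depends only on the initial dipole, and is equivariant under $G$.*

*(iii) Almost surely, a fixed point other than $g(0)$ and $g(\infty)$ is never an endpoint of the dipole of a cell, nor of its left limit.*

**Proof.** We first prove (i) under the following assumption:

$(*)$ along every lineage, $\log\rho$ is bounded on bounded time intervals.

Follow Eve until the first mark with $|z|$ between $1$ and $\rho(c_{t-})$, pass to the newborn cell, and repeat. These switches occur at rate $|\log\rho(c_t)|$. By the strong Markov property, the marks met up to the $k$-th switch are those of a stopped Poisson point process. The cascades left aside, including the remainders of the abandoned cells, are independent.

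We check that the switches do not accumulate. This is clear for (a). For (b) and (c), let $w$ be $\sigma^{-1}(\infty)$ or $g^{-1}(\infty)$, reading $z$ as $r$ in the first case. A right step replaces $w$ by $w-z$, and a left step replaces $\iota(w)$ by $\iota(w)-\iota(z)$. The measure $\mu$ is invariant under dilations, rotations and $\iota$. So, up to each switch, $\log|w|$ is a stopped Lévy process with a fixed law. It is locally bounded, and hence so is the switching rate.

Finally, by $(*)$, any lineage meets only finitely many marks in a bounded time interval at which the two rules disagree. So every triangle is reached in finitely many generations. This proves (i) under $(*)$, which clearly holds for (a) and (b).

The cascade from $(\sigma a_\lambda,ga_\lambda U)$ with marks $z$ is the system from $(\sigma,g)$ with marks $\lambda Uz$ and threshold $\lambda$. Thus (ii) follows from rule (a).

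The set of endpoints in (iii) is a countable union of closed ranges of paths of finite variation. It is Lebesgue-null because $n\ge2$. By the argument just given, its law is invariant under the stabiliser of $(g(0),g(\infty))$, which acts transitively on all other points. Fubini's theorem gives (iii). Applied to the point $\infty$, this gives $(*)$ for rule (c). ∎

### 3.3 The isotropic cumulant function

A Möbius map $g$ with $g(w)=\infty$, $w\in\mathbb R^n$, satisfies

$$|g(v)-g(v')|=\frac{C\,|v-v'|}{|v-w|\,|v'-w|}.$$

It follows that $g_*\mu=K_{g(0),g(\infty)}$. In particular, $K$ is equivariant under $G$. It also follows that $g(z)$ is at least as close to $x$ as to $y$ exactly when $|z|\le|w|$. So rule (c) follows the longer dipole, and rule (b) follows the longer boundary interval.

Under rule (c), the size $X_t=y_t-x_t$ of a cell is an isotropic self-similar Markov process of index $0$. Each jump gives birth to a cell of size $-\Delta X_t$. This is the cell system of [DP, Section 3.1]. The assumption $X_t\to0$ is used there to rank the children, and any measurable labelling will do for us.

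Write $K=K_{0,e_1}$, and let $v_-\le v_+$ be the numbers $|v|$ and $|e_1-v|$ in increasing order. For $0<q<n$, put

$$\Psi(q)=\int(v_+^q-1)\,\mathrm dK,\qquad\Lambda(q)=\int v_-^q\,\mathrm dK,\qquad\kappa=\Psi+\Lambda .$$

Then $\mathbb E|X_t|^q=|X_0|^qe^{t\Psi(q)}$, and $\kappa$ is the isotropic cumulant function of [DP]. Let $\ell_u$ be the initial length of the dipole of cell $u$. By the compensation formula,

$$m(q):=\ell_\varnothing^{-q}\,\mathbb E\sum_{|u|=1}\ell_u^q=\begin{cases}1+\kappa(q)/|\Psi(q)|&\text{if }0<q<n\text{ and }\Psi(q)<0,\\ +\infty&\text{otherwise.}\end{cases}\tag{3.2}$$

**Proposition 3.2.** *The function $\kappa$ is given by (1.1). If $2\le n\le7$, it is positive. If $n\ge8$, it has two roots $\delta_n\in(2,n/2)$ and $n-\delta_n$, and is negative between them.*

**Proof.** The Riesz composition formula [La] states that, for $a,b>0$ with $a+b<n$,

$$J(a,b):=\int\frac{|v|^{a-n}|e_1-v|^{b-n}}{|\mathbb S^{n-1}|}\,\mathrm dv=\frac{\Gamma(\frac n2)\,\Gamma(\frac a2)\,\Gamma(\frac b2)\,\Gamma(\frac{n-a-b}2)}{2\,\Gamma(\frac{n-a}2)\,\Gamma(\frac{n-b}2)\,\Gamma(\frac{a+b}2)}.$$

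By dominated convergence, $\kappa(q)=\lim_{\varepsilon\downarrow0}\,[2J(q+\varepsilon,\varepsilon)-J(\varepsilon,\varepsilon)]$. Expanding the Gamma functions gives $J(\varepsilon,\varepsilon)=2/\varepsilon+O(\varepsilon)$ and

$$2J(q+\varepsilon,\varepsilon)=\frac2\varepsilon+\psi(1)+\psi\Big(\frac n2\Big)-\psi\Big(\frac q2\Big)-\psi\Big(\frac{n-q}2\Big)+O(\varepsilon).$$

This proves (1.1).

The function $\kappa$ is strictly convex and symmetric about $n/2$. Its minimum $\psi(1)+\psi(n/2)-2\psi(n/4)$ decreases in $n$, because $\psi'$ is decreasing. This minimum equals

$$4\log2+\tfrac25-\pi=0.0309\ldots\quad\text{for }n=7,\qquad\qquad-\tfrac16\quad\text{for }n=8 .$$

Finally, $\kappa(2)=2/(n-2)>0$ for $n\ge8$. ∎

## 4. The growth-fragmentation embedded in the pleated plane

### 4.1 The cascade fills its half-plane

**Lemma 4.1.** *Almost surely, the triangles of the cascade cover almost all of $O_c$. Moreover, every open subarc of the ideal boundary of $O_c$ contains the boundary interval of a child of some triangle.*

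**Proof.** By equivariance, we may assume that $O_c$ is a Euclidean half-disc of diameter $1$. Use rule (b). The diameter of a cell decreases to $0$, and does so only by jumps. So its initial half-disc is covered, up to a null set, by its triangles and the half-discs of its children.

The diameters of the children sum to that of the parent, and each is at most half of it. The diameters in generation $k$ therefore sum to $1$ and are at most $2^{-k}$. The corresponding half-discs have total Euclidean area at most $2^{-k}$. Both claims follow. ∎

By Lemma 3.1(ii), the law $Q_O$ of these triangles depends only on the half-plane $O=O_c$.

### 4.2 A re-rooting formula

Let $\varphi$ be distributed according to the Haar measure of $\mathrm{PSL}_2(\mathbb R)$, and let $T$ be the triangle $\varphi(-1,0,\infty)$. Beyond the three sides of $T$, run independent cascades from states of the form $(\sigma,\sigma)$. This defines an invariant $\sigma$-finite measure $\mathsf M$ on pairs $(T,\mathbf T)$. As $T$ has finite area, we can normalise it by $\mathsf M(o\in T)=1$.

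**Proposition 4.2.** *For every measurable $F\ge0$,*

$$\mathsf M\Big[\sum_{T'\in\mathbf T}F(T,T',\mathbf T)\Big]=\mathsf M\Big[\sum_{T'\in\mathbf T}F(T',T,\mathbf T)\Big].$$

**Proof.** We may restrict to $T'\neq T$. The three sides of $T$ contribute equally, so we take $T'$ beyond $\varphi(0,\infty)$.

Call the steps $R_r$ with $r\le1$ and $L_r$ with $r>1$ *small*, and call the others *large*. Let $W_t$ be the expected counting measure of the timed step sequences of lineages on $[0,t]$. By the Mecke formula, $W_t$ is obtained as follows. Take a Poisson point process of small steps, insert $k$ large steps with intensity $\mathrm ds\,\mathrm dr/r$ at ordered times, and sum over $k\ge0$.

This measure has two symmetries.

- By rule (a), it is invariant under conjugating all steps by a dilation.
- With $\jmath(v)=-1/v$, we have $\jmath R_r^{-1}\jmath=L_{1/r}$ and $\jmath L_r^{-1}\jmath=R_{1/r}$. This operation preserves $\mathrm dr/r$ and, up to a null set, the small steps. So $W_t$ is invariant under reversing time and replacing each step $s$ by $\jmath s^{-1}\jmath$.

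By the Mecke formula again, the sum over $T'$ is an integral against a constant multiple of

$$\mathrm d\varphi\;\mathrm dt\;W_t(\mathrm d\mathbf s)\;\frac{\mathrm dr}r .\tag{4.1}$$

Here $T'=\varphi\pi(0,r,\infty)$, where $\pi$ is the ordered product of $\mathbf s$. The data determine the chain of triangles from $T$ to $T'$. Each complementary half-plane $O$ of this chain is filled independently according to $Q_O$.

Put $\varphi'=\varphi\pi a_r\jmath$. Let $\mathbf s'$ be the time reversal of $\mathbf s$, with each step $s$ replaced by $\jmath a_r^{-1}s^{-1}a_r\jmath$. Its product $\pi'$ satisfies $\varphi'\pi'=\varphi a_r\jmath$. Hence

$$\varphi'(-1,0,\infty)=T',\qquad\varphi'\pi'(0,r,\infty)=T,$$

and $(\varphi',\mathbf s',r)$ describes the same chain, traversed backwards.

The map $(\varphi,\mathbf s,r)\mapsto(\varphi',\mathbf s',r)$ preserves (4.1). This follows from the two symmetries of $W_t$ and the right invariance of Haar measure. ∎

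### 4.3 Proof of Theorem 1.1

**Existence.** Let $\mathbb P$ be the restriction of $\mathsf M$ to $\{o\in T\}$. By Lemma 4.1 and the invariance of $\mathsf M$, any fixed point $p$ lies in a triangle $\mathsf M$-almost everywhere. Proposition 4.2 then gives

$$\mathsf M\big[\mathbf 1_{o\in T}F(\mathbf T)\big]=\mathsf M\big[\mathbf 1_{p\in T}F(\mathbf T)\big].$$

So $\mathbf T$ is invariant under $\mathbb P$.

Define $f$ as the identity on $T(o)$, and by (3.1) on the other triangles. We claim that, given $\mathbf T$, it extends to a pleated map whose law is the Haar bending.

Condition on the times and moduli of all marks. The directions $\theta_T$ of the triangles are then independent and uniform. For a finite set $S$ of triangles other than $T(o)$, define $f^S$ by replacing each $\theta_T$ with the direction of the last element of $S$ on the way to $T$, with $T$ included. Use $e_1$ if there is no such element.

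If all directions beyond a state $(\sigma,g)$ equal $Ue_1$, the conjugation relations show that (3.1) is $gU\sigma^{-1}$ on all the triangles beyond it. Thus $f^S$ is obtained from the inclusion by Haar rotations about the sides $e_T$, $T\in S$, applied from the root outwards. In particular it is a pleated map, and its law is invariant under $B_{e_T}$ for $T\in S$.

As $S$ increases to all triangles, $f^S\to f$ on each triangle, by dominated convergence in the ordered products. So $f$ extends to a pleated map. Its law is invariant under every $B_{e_T}$, and Proposition 2.1 proves the claim.

The Haar bending is equivariant, so (I) holds. By Lemma 3.1(ii), the cascade beyond $e$ has a law that depends only on $e$ and is invariant under rotations about $e$. Given $e$, it is independent of the rest. This gives (M). The remaining assertions of the theorem were proved in Section 3.3.

**Uniqueness.** Suppose that (I) and (M) hold. The theorem of Curien and Werner determines the law of $\mathbf T$.

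In (M), the pair of restrictions is invariant under a simultaneous rotation about $e$. The two restrictions are conditionally independent, so the pair is also invariant under rotating only one of them. Hence the conditional law of $[f]$ given $\mathbf T$ is invariant under $B_e$ for each side $e$ of $T(o)$.

By (I), the same is true for $T(p)$, simultaneously for all $p$ in a countable dense set. It therefore holds for every side, and the conditional law is the Haar bending. ∎

## 5. The phase transition

Unless stated otherwise, cascades are labelled by rule (c). We write $(x_u,y_u)$ for the initial dipole of cell $u$, and identify a dipole with the geodesic of $\mathbb H^d$ joining its endpoints.

### 5.1 The dense phase

**Proposition 5.1.** *If $n\le7$, the image triangles of a cascade almost surely have a dense union in $\mathbb H^d$.*

**Proof.** *Step 1: a lineage of growing dipoles.* By (3.2) and Proposition 3.2, $m(q)>1$ for all $q\ge0$. Consider a parent with initial length $\ell$ and initial first endpoint $x$. Call its child $N$-*good* if:

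- it is born within time $N$ of the parent;
- its length lies in $[\ell/N,N\ell]$;
- its first endpoint is within $N\ell$ of $x$.

Let $m_N$ be the version of $m$ that counts only good children. It is finite and continuous, and increases to $m$. Children longer than their parent's initial dipole occur with positive probability, so $m_N(q)\to\infty$ as $q\to\infty$ when $N$ is large. By compactness, we can fix $N$ with $\inf_{q\ge0}m_N(q)>1$.

Consider the descendants in generation $k$, through good children only, that are at least twice as long as their ancestor. By Cramér's theorem, their mean number is $(\inf_{q\ge0}m_N(q))^{k+o(k)}$. This exceeds $1$ for some $k$, and we obtain a supercritical Galton–Watson process. So, with probability $p_0>0$, there are cells $u_0=\varnothing,u_1,\ldots$ with

$$2\le\ell_{u_{j+1}}/\ell_{u_j}\le N^k,\qquad|x_{u_j}-x_\varnothing|\le C\ell_{u_j}.$$

The top of the $j$-th geodesic has height $\ell_{u_j}/2$. On this event, therefore, every point of the vertical ray above the top of the initial geodesic is within a constant hyperbolic distance $C'$ of one of these geodesics.

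*Step 2: approaching a given point.* Suppose that $P\in\mathbb H^d$ is within $C'$ of the initial dipole, and let $\eta>0$. Then the cascade has an image triangle within $\eta$ of $P$ with probability at least some $p_1(\eta)>0$.

Indeed, by Lemma 3.1(ii), we may take $g=\mathrm{id}$ and $P=(v,1)$ with $v$ in a fixed ball. With positive probability, the Eve cell of Section 3.1 stays close to the identity until it receives a mark $z$ close to $v$. This mark creates a side close to the vertical geodesic above $z$. A finite net of values of $v$ makes the bound uniform.

*Step 3: conclusion.* Now let $P$ and the initial dipole be arbitrary. After an isometry, $P$ lies on the vertical ray of Step 1. Enumerate the cells so that ancestors precede descendants. Apply Step 2 to the first cell whose initial dipole passes within $C'$ of $P$. The cascade thus comes within $\eta$ of $P$ with probability at least $p_0p_1(\eta)$.

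This bound is uniform in the initial dipole, and Eve's infinitely many children start conditionally independent cascades. So the probability is $1$. ∎

### 5.2 The boundary curve

From now on $n\ge8$ and $\delta=\delta_n$. For $q\in(\delta,n-\delta)$, we have $\Psi(q)<0$ and $m(q)<1$. Also $m(\delta)=1$.

We consider a cascade with a bounded half-plane and a finite initial dipole $(x,y)$. Let $I_u$ be the closed boundary interval of the initial half-plane of cell $u$.

**Proposition 5.2.** *Almost surely, there is a continuous map $\gamma:I_\varnothing\to\mathbb R^n$ sending the vertices of each triangle to the corresponding vertices of its image. The range $\Gamma$ of $\gamma$ has Hausdorff dimension at most $\delta$. If $F$ is a fixed compact set of dimension less than $n-\delta$, then almost surely $\Gamma\cap F\subset\{x,y\}$.*

**Proof.** Fix $q\in(\delta,n-\delta)$ and let $A_u=\sum_i\ell_{ui}$.

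*A moment bound.* Let $s_t$ be the ratio of the length of Eve's newborn child at time $t$ to $|X_{t-}|$. Since $|X_t|\le|X_{t-}|(1+s_t)$, the children born before time $1$ have total length at most $\ell_\varnothing\prod_{t\le1}(1+s_t)$. The product has $q$-th moment $\exp\int((1+v_-)^q-1)\,\mathrm dK$, which is finite because $q<n$. Minkowski's inequality over unit time intervals, together with $\Psi(q)<0$, gives

$$\mathbb E A_\varnothing^q\le C\ell_\varnothing^q,\qquad\mathbb E\sum_{|u|=k}A_u^q\le C\ell_\varnothing^q\,m(q)^k .\tag{5.1}$$

In particular, the two endpoints of each cell converge as its age tends to infinity. Their limits coincide, since $\mathbb E|X_t|^q\to0$.

*Construction.* Let $\gamma_0$ be the affine map from $I_\varnothing$ onto $[x,y]$. Obtain $\gamma_{k+1}$ from $\gamma_k$ by modifying it on each $I_u$ with $|u|=k$. There, take the absolutely continuous function that starts from $x_u$ and has derivative

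$$\sum_i\mathbf 1_{I_{ui}}\frac{y_{ui}-x_{ui}}{|I_{ui}|}.$$

The endpoints of a cell move only by jumps and have a common limit. So this function ends at $y_u$ and maps each $I_{ui}$ affinely onto $[x_{ui},y_{ui}]$. It also takes the required values at the vertices of the triangles created by $u$, and later modifications leave those values unchanged.

Its range $\Sigma_u$ is a curve of length $A_u$, and $\|\gamma_{k+1}-\gamma_k\|_\infty\le2\sup_{|u|=k}A_u$. By (5.1), the $\gamma_k$ are continuous and converge uniformly to some $\gamma$. Moreover, $D_u=\operatorname{diam}\gamma(I_u)$ satisfies (5.1) in place of $A_u$.

*Covering.* Every point of $\Gamma$ is within $\varepsilon$ of some $\Sigma_u$ with $u=\varnothing$ or $D_u>\varepsilon$. So $\Gamma$ is covered by at most

$$1+\frac{A_\varnothing}\varepsilon+\sum_u\Big(1+\frac{A_u}\varepsilon\Big)\mathbf 1_{D_u>\varepsilon}$$

balls of radius $2\varepsilon$. For $\varepsilon\le 1$ this has mean at most $C\varepsilon^{-q}$. Hence $\dim\Gamma\le\delta$, and the $\varepsilon$-neighbourhood of $\Gamma$ has mean volume at most $C\varepsilon^{n-q}$.

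*Hitting estimate.* By Lemma 4.1, $\Gamma$ is the closure of the set of image vertices. Its law is therefore invariant under the stabiliser of $(x,y)$. Let $\mathcal B$ be a closed ball avoiding $x$ and $y$. Any two of its points $p,p'$ are related by an element of a fixed compact subset of the stabiliser. So, for small $\varepsilon$,

$$\mathbb P\big(\Gamma\cap B(p,\varepsilon)\ne\emptyset\big)\le\mathbb P\big(\Gamma\cap B(p',C\varepsilon)\ne\emptyset\big).$$

Averaging over $p'\in\mathcal B$ bounds the left-hand side by $C\varepsilon^{n-q}$. Choose $q$ with $\dim F<n-q$ and sum over small covers of $F\cap\mathcal B$. This proves the last claim. ∎

### 5.3 A martingale and the Hausdorff dimension

The lower bound uses both roots of $\kappa$. Define

$$h_{x,y}(p)=\left(\frac{|x-y|}{|p-x|\,|p-y|}\right)^{n-\delta},\qquad h_u=h_{x_u,y_u}.$$

Since $0<\delta<n/2$, scaling gives, for $0<\beta<\delta$,

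$$\int h_{x,y}=c\,|x-y|^\delta,\qquad\sup_p\int\frac{h_{x,y}(p')}{|p-p'|^{\beta}}\,\mathrm dp'\le C_\beta|x-y|^{\delta-\beta}.\tag{5.2}$$

**Lemma 5.3.** *The measures $\nu_k(\mathrm dp)=\sum_{|u|=k}h_u(p)\,\mathrm dp$ form a martingale.*

**Proof.** The quantity $h_{x,y}(p)$ is the length of the dipole after inversion about $p$, raised to the power $n-\delta$. By the equivariance of $K$,

$$\int\big(h_{x,v}+h_{v,y}-h_{x,y}\big)(p)\,K_{x,y}(\mathrm dv)=\kappa(n-\delta)\,h_{x,y}(p)=0 .$$

The integral of the absolute value is at most $Ch_{x,y}(p)$.

Add to $h_{x_t,y_t}(p)$ the values $h_i(p)$ of Eve's children born by time $t$. By Lemma 3.1(iii) and the compensation formula, the sum is a nonnegative local martingale. Thus $\mathbb E\sum_ih_i(p)\le h_\varnothing(p)$.

Both sides have the same integral in $p$, by (5.2) and $m(\delta)=1$. So equality holds for almost every $p$, and the branching property concludes the proof. ∎

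**Proposition 5.4.** *Almost surely, $\dim\Gamma=\delta$.*

**Proof.** Take $\beta<\delta$ so close to $\delta$ that $q=2\delta-\beta<n-\delta$. Let $\mathcal E$ denote mutual energy for the kernel $|p-p'|^{-\beta}$. By (5.2),

$$\mathcal E(h_{x,y},h_{x',y'})\le C\,|x-y|^\delta\,|x'-y'|^{\delta-\beta}.$$

Order the pairs of Eve's children by birth time. By Lemma 5.3 and the Markov property, the children born after time $t$ have total conditional mean density $h_{x_t,y_t}$. The compensation formula then gives

$$\mathbb E\sum_{i\ne i'}\mathcal E(h_i,h_{i'})\le\frac{C\ell_\varnothing^q}{|\Psi(q)|}\int v_-^\delta\,v_+^{\delta-\beta}\,\mathrm dK\le C'\ell_\varnothing^q .$$

The integral converges because $\delta>0$ and $q<n$. Decomposing pairs of cells according to their last common ancestor, we obtain

$$\mathbb E\,\mathcal E(\nu_k,\nu_k)\le C\ell_\varnothing^q\sum_{j=0}^km(q)^j,$$

which is bounded in $k$.

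For a ball $\mathcal B$ of radius $R$, we have $\nu_k(\mathcal B)^2\le(2R)^\beta\mathcal E(\nu_k,\nu_k)$. So the martingale is bounded in $L^2$ on bounded sets. It converges vaguely to a measure $\nu$ with mean density $h_\varnothing$. In particular, $\nu\ne0$ with positive probability. By lower semicontinuity, $\nu$ has finite energy almost surely.

The mass of $h_u$ outside $B(x_u,\varepsilon)$ is at most $C\ell_u^\delta(\ell_u/\varepsilon)^{q-\delta}$, and $x_u\in\Gamma$. The mean mass of $\nu_k$ at distance more than $\varepsilon$ from $\Gamma$ is therefore $O(m(q)^k)$. So $\nu$ is carried by $\Gamma$.

The energy method gives $\dim\Gamma\ge\beta$ with positive probability. This probability does not depend on the initial dipole, and Eve has infinitely many independent children. So it equals $1$. Let $\beta\uparrow\delta$. ∎

### 5.4 Proof of Theorem 1.2

Part 1 follows from Proposition 5.1. Indeed, by Lemma 4.1, every half-plane contains the half-plane of one of countably many sub-cascades.

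Let $n\ge8$. The three cascades around $T(o)$ define a continuous map $\gamma$ on $\partial\mathbb H^2$. By Lemma 4.1 and Proposition 5.4, every non-trivial arc has an image of dimension $\delta$. It remains to show that $f$ and $\gamma$ together form a continuous injection $\bar f$ of the closed disc.

**Continuity.** Let $p_k\to\xi\in\partial\mathbb H^2$. Since $f$ is Lipschitz, we may assume that $p_k$ lies in a triangle $T_k$. Pass to a subsequence along which the vertices of $T_k$ converge.

If all three vertices tend to $\xi$, the vertices of $f(T_k)$ tend to $\gamma(\xi)$, and so does $f(p_k)$.

Otherwise, $T_k$ contains a point $p_k'$ in a fixed compact set, and has a vertex $\xi_k\to\xi$. The distance from $p_k'$ to $p_k$ tends to infinity. The angle at $p_k'$ between $p_k$ and $\xi_k$ tends to $0$. The map $f$ preserves both quantities, and $f(p_k')$ stays bounded. Hence $f(p_k)\to\lim\gamma(\xi_k)=\gamma(\xi)$.

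**The two sides of a geodesic.** We claim that, almost surely, for every side $e$ of a triangle,

$$\text{the images of the two closed half-discs bounded by }e\text{ meet only in }\bar f(\bar e).\tag{5.3}$$

By (I), it suffices to treat the side in (M), for which the two restrictions are conditionally independent.

At infinity, one of the two arcs has dimension at most $\delta<n-\delta$. So Proposition 5.2 applies to the other, with $F$ the first arc.

Inside $\mathbb H^d$, we may apply an independent Haar rotation about $f(e)$ to one half. Consider images of compact sets, at positive distance from $f(e)$. Each is covered by $O(\varepsilon^{-2})$ balls of radius $\varepsilon$. Two given balls meet after the rotation with probability $O(\varepsilon^{n-1})$. The two pieces thus meet with probability $O(\varepsilon^{n-5})$, which tends to $0$. This proves (5.3).

**Injectivity.** Suppose that $\bar f(p)=\bar f(p')=P$ with $p\ne p'$. Let $\mathcal S$ be the open geodesic segment joining $p$ to $p'$.

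Assume first that $\mathcal S$ crosses no side transversally. If it meets a triangle, it lies inside that triangle. If not, there are sides passing arbitrarily close to a given point of $\mathcal S$ without crossing it, and these converge to the geodesic containing $\mathcal S$. In both cases $f$ is isometric on $\mathcal S$, which contradicts $\bar f(p)=\bar f(p')$.

Assume now that $\mathcal S$ crosses a side $e$ of a triangle. By (I), the part beyond $e$ is a cascade. Let $(x_t,y_t)$ be the dipole of its Eve cell. For small $t$, the side of this cell still separates $p$ from $p'$.

At a mark occurring at such a time, two sides of the new triangle separate $p$ from $p'$. By (5.3), $P$ is the common endpoint of their images. This endpoint is $y_t$ for a right step and $x_t$ for a left step. Both kinds of step occur at arbitrarily small times, so $P=x_0=y_0$. This is impossible.

Thus $\bar f$ is a continuous injection of a compact space, and hence an embedding. ∎

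### 5.5 Comments on the Markov property

Condition (M) says that the surface beyond a side remembers only that side. If it were also allowed to remember the tangent plane of the preceding triangle, there would be other examples, such as the flat plane. We do not classify these. We also leave open whether, for $n\ge8$, the Jordan curve alone determines the pleated plane.
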